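\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\G{\mathbb{G}}
\def\D{\mathbb{D}}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\cY{\mathcal{Y}}
\def\cJ{\mathcal{J}}
\def\gl{\mathfrak{gl}}
\def\ip{\mathbin{\lrcorner}}

\begin{document}
\title{Hyperbolic complete intersections of optimal multidegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for all but finitely many types $(N;d_1,\ldots,d_c)$ with $d_j\geq 2$, almost every complete intersection of multidegree $(d_1,\ldots,d_c)$ in $\P^N$ is Kobayashi hyperbolic if and only if it contains no line. In dimension $n=N-c$ this means $d_1+\cdots+d_c\geq 2n+c-1$. The codimension is arbitrary, and the equations may all be quadrics. This proves the sharp form of Demailly's conjecture on complete intersections for almost every member, outside a finite list of types. We also prove that the variety of lines of almost every complete intersection is hyperbolic when its dimension is small compared with $N$.
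\end{abstract}

\maketitle

\section{Introduction}\label{s0}

This paper determines, up to finitely many cases, the multidegrees in which hyperbolic complete intersections exist. The method turns entire curves on many members of a family into one algebraic curve, with a vector bundle of small height, on a single member. We then show that no such bundle exists.

An \emph{entire curve} in a complex projective variety $X$ is a nonconstant holomorphic map $\C\to X$, and $X$ is \emph{hyperbolic} if it has none. By Brody \cite{Bro78} this is equivalent to Kobayashi hyperbolicity, and it is an open condition in projective families for the Euclidean topology. A \emph{type} is a tuple $(N;d_1,\ldots,d_c)$ with $1\leq c<N$ and $2\leq d_1\leq\cdots\leq d_c$. We put
$$n=N-c,\qquad \Delta=d_1+\cdots+d_c,\qquad U=\bigoplus_{j=1}^c H^0(\P^N,\O(d_j)),$$
and we write $X_F\subset\P^N$ for the zero locus of $F\in U$. \emph{Almost every} refers to Lebesgue measure on $U$, and \emph{general} to the Zariski topology.

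Our starting point is the work of Garcia-Fritz and Urz\'ua \cite{GFU20}. They constructed hyperbolic complete intersection surfaces of every multidegree in codimension at least $8$, as evidence for \cite[Conjecture 0.18]{Dem18}. That conjecture predicts that a generic complete intersection is hyperbolic as soon as $\Delta\geq 2n+c$. Thus only the sum of the degrees should matter, and many equations of low degree should do as well as one of high degree.

The obvious obstruction comes from lines. Every $X_F$ contains a line if $\sum(d_j+1)\leq 2N-2$, and a general one contains none otherwise \cite{DM98}. We prove that there is no other obstruction (see Section \ref{s4}).

\begin{theorem}\label{main}
For all but finitely many types, the following are equivalent.
\begin{itemize}
\item[(a)] $\sum_j(d_j+1)\geq 2N-1$, that is, $\Delta\geq 2n+c-1$.
\item[(b)] A general $X_F$ contains no line.
\item[(c)] Some $X_F$ is hyperbolic.
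\item[(d)] The $F$ for which $X_F$ is smooth of dimension $n$ and hyperbolic form an open subset of full measure in $U$.
\end{itemize}
\end{theorem}

For example, if $n$ is large, then almost every intersection of $2n-1$ quadrics in $\P^{3n-1}$ is hyperbolic, while every intersection of $2n-2$ quadrics in $\P^{3n-2}$ contains a line. When the degrees have very different sizes, the proof passes through the following result.

\begin{theorem}\label{fano}
If $\Delta$ exceeds an absolute constant and $\sum_j(d_j+1)\geq 1.9N$, then the variety of lines of almost every $X_F$ is hyperbolic.
\end{theorem}

Let us describe the method. Suppose that a map from a curve to $X_F$ follows every first order deformation of $F$. As in the work of Clemens, Ein and Voisin \cite{Cl86,Ein88,Vo96}, this produces a subbundle of a trivial bundle whose height is $N+1$ times the degree of the map. If $\Delta$ is large, no such subbundle exists. In Section \ref{s2} we obtain a weaker form of this situation from a set of nonhyperbolic members of positive measure. The deformations are now available only in a subspace $B\subset U$, about which we know nothing except that its codimension is roughly $\Delta\log\Delta$.

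The main difficulty is this loss. For quadrics, the number of missing directions is larger than the number of equations and than the height we must bound. In Section \ref{s3} we show that the missing directions nevertheless change the height by only $o(\Delta)$. For the equations of low degree this comes from generic smoothness (Lemma \ref{sard}). For those of high degree it comes from contraction with a product of forms of small degree (Lemma \ref{high}). What remains are the curves which lie on a slowly moving line. Lemma \ref{nearline} shows that this line is contained in most of the hypersurfaces, and Theorem \ref{fano} disposes of that case.

The closest earlier work is that of Guo, Hou and Xie \cite{GHX26a}, who proved the case $c=1$ of Theorem \ref{main} for large $N$, together with finer results on the exceptional set. Section \ref{s2} is based on their ideas: polynomial discs with a dual tuple, the coarea formula combined with a degree bound, the discarding of expensive directions, and the passage to a limit current. We give a self-contained version which also applies to Grassmannians. For $n=2$, their recent proof of the Green--Griffiths--Lang conjecture for surfaces \cite{GHX26b} reduces hyperbolicity to the absence of rational and elliptic curves. Complete intersections of high degree were treated by Brotbek \cite{Br14,Br17}. The algebraic counterpart of Theorem \ref{main}, on the genus of curves in a very general complete intersection, was recently completed by Seo \cite{Seo26}, after \cite{Ein88,Vo96,CR19,BP26}. It has the same threshold for $n\geq3$, and we do not use it.

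Our result has two limitations. We do not prove that the set in (d) contains a Zariski open set, or even the very general member. We also do not compute the finite list of excluded types.

\section{General complete intersections}\label{s1}

\begin{notation}
Let $V=\C^{N+1}$ and $S_t=\Sym^tV^*$. We identify $S_t^*$ with $\Sym^tV$, and we define contraction by $\langle G\ip\phi,G'\rangle=\langle\phi,GG'\rangle$. For $a\in\gl=\mathrm{End}(V)$, let $a\cdot F\in U$ be the derivative of $F$ along the linear vector field $a$. Let $I_F\subset U$ consist of the tuples whose entries lie in the ideal $(F_1,\ldots,F_c)$, and put $J_F=\gl\cdot F+I_F$.

Let $r\in\{1,2\}$, and let $\G$ be the Grassmannian of $r$-dimensional subspaces $\Lambda\subset V$. It has dimension $g\leq rN$, and $\det T_\G=\O(N+1)$. We put
$$Z_F=\{\Lambda\in\G: F|_\Lambda=0\},\qquad \delta_r(d)=\binom{d+r-1}{r},\qquad \Delta_r=\sum_j\delta_r(d_j).$$
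Thus $Z_F$ is $X_F$ for $r=1$, and it is the variety of lines of $X_F$ for $r=2$.
\end{notation}

By Bertini's theorem, a general $F$ has the following property for both values of $r$:
\begin{equation}\label{transv}
\gl\to\bigoplus_j\Sym^{d_j}\Lambda^*,\quad a\mapsto (a\cdot F)|_\Lambda,\quad\text{is onto for all }\Lambda\in Z_F.
\end{equation}
In particular $Z_F$ is empty, or smooth of the expected dimension.

Outside Section \ref{s2}, we assume that $\Delta$ is sufficiently large and that
\begin{equation}\label{standing}
\Delta+c\geq1.9N.
\end{equation}
There the symbols $O$ and $o$ refer to $\Delta\to\infty$, and they are uniform in all other data. Since $c\leq\Delta/2$, condition \eqref{standing} gives $N\leq\Delta$ and $2\Delta+c-3N\geq\Delta/8$. We fix
$$L=\log\Delta,\qquad \varepsilon=L^{-7},\qquad t_0=\lceil 3/\varepsilon\rceil,\qquad D=L^{17}.$$

\begin{lemma}\label{lowcurves}
For general $F$, every irreducible curve of degree at most $t_0$ in $X_F$ is a line, and distinct lines in $X_F$ are disjoint.
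\end{lemma}

\begin{proof}
Consider the irreducible curves of degree $e\leq t_0$ which span a $\P^s$, where $2\leq s\leq e$. Such a curve is determined by any $e^2+1$ of its points, so these curves depend on at most $(s+1)N+2t_0^3$ parameters. A general hyperplane section spans the hyperplane, so the curve imposes at least $sd+1$ conditions on forms of degree $d$. Now
$$s\Delta+c-(s+1)N=(2\Delta+c-3N)+(s-2)(\Delta-N)\geq\Delta/8>2t_0^3.$$
The same count with $s=e=2$ excludes two meeting lines.
\end{proof}

\begin{lemma}\label{sard}
A general $F$ has the following property. Let $E\subset\bigoplus_{t\leq d_c}\Sym^tV$ be any graded subspace which is stable under contraction, and let $m=\dim E$. Then the space $\Phi$ of elements of $\bigoplus_jE_{d_j}\subset U^*$ which annihilate $J_F$ has dimension at most $m^3$.
\end{lemma}

\begin{proof}
There are finitely many possibilities for the dimensions $e_t=\dim E_t$. Fix one, and let $\mathcal H$ be the variety of all such $E$. We have $E_t\subset E_1\otimes E_{t-1}$ for $t\geq2$. Hence the fibres of the map $E\mapsto E_1$ have dimension at most $\sum_te_te_1e_{t-1}\leq m^3$. As $GL(V)$ is transitive on the target, each orbit in $\mathcal H$ has dimension at least $\dim\mathcal H-m^3$.

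Partition $\mathcal H$ into finitely many smooth invariant strata. Over a stratum $\mathcal H'$, the pairs $(E,F)$ with $F_j\perp E_{d_j}$ for all $j$ form a vector bundle. Let $F$ be a regular value of the projections to $U$ of all these bundles. Then at each such pair $(E,F)$, the derivative $T_E\mathcal H'\to\bigoplus_jE_{d_j}^*$ of the section defined by $F$ is onto. On the tangent space to the orbit it is given by restricting $a\cdot F$ to $E$. So the image of $\gl\cdot F$ in $\bigoplus_jE_{d_j}^*$ has codimension at most $m^3$.

Given $E$ as in the statement, replace it by the span of all contractions of the components of elements of $\Phi$. This does not change $\Phi$ or increase $m$. Since $\Phi\perp I_F$, we now have $F_j\perp E_{d_j}$ for all $j$, and the previous paragraph applies.
\end{proof}

\begin{lemma}\label{matrix}
A general $F$ has the following property. Let $\ell\subset V$ be any two-dimensional subspace, let $0\neq y\in\ell$, and let $0\leq k_j\leq d_j$. Let $\Gamma_j=y^{d_j-k_j}\Sym^{k_j-1}\ell$, which has dimension $k_j$. Then the space
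$$\Big\{\psi\in\bigoplus_j\Gamma_j:\ \sum_j\langle\psi_j,\partial_vF_j\rangle=0\text{ for all }v\in V\Big\}$$
has dimension at most $\max\{\sum k_j-N+1,0\}+\sqrt{2N}$.
\end{lemma}

\begin{proof}
Choose a basis with $y=e_0$ and $\ell=\langle e_0,e_1\rangle$. The conditions for $v=e_2,\ldots,e_N$ form a matrix with $N-1$ rows and $\sum k_j$ columns. Its entries are nonzero multiples of distinct coefficients of $F$. So its rank drops by $\rho$ in codimension at least $\rho^2$ in $U$. The flags $\langle y\rangle\subset\ell$ depend on $2N-1$ parameters.
\end{proof}

We call $F$ \emph{good} if it satisfies \eqref{transv} and the conclusions of these three lemmas.

\section{From entire curves to algebraic curves}\label{s2}

Let $C$ be a smooth connected projective curve, and let $\varphi\colon C\to Z_F$ be nonconstant. Throughout the paper, \emph{degrees and slopes on $C$ are divided by} $\deg\varphi^*\O(1)$. Thus the tautological subbundle $\Lambda\subset V\otimes\O_C$ has degree $-1$. Let $\gl_\Lambda$ be the stabilizer of $\Lambda$ in $\gl$.

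\begin{definition}\label{relation}
Let $B\subset U$ be a linear subspace. A \emph{relation bundle} for $(\varphi,B)$ is a subbundle $M\subset(B\oplus\gl)\otimes\O_C$ of corank $g$ such that, at every point of $C$,
\begin{equation}\label{rel}
0\oplus\gl_\Lambda\subset M,\qquad (G+a\cdot F)|_\Lambda=0\ \text{ for all }(G,a)\in M.
\end{equation}
Its \emph{height} is $\hgt M=-\deg M\geq0$.
\end{definition}

For instance, suppose that for each $G\in B$ the map $\varphi$ follows $F+tG$ to first order, with velocity $\xi_G\in H^0(\varphi^*T_\G)$ depending linearly on $G$. Then the pairs $(G,a)$ such that $a$ induces the tangent vector $\xi_G$ form a relation bundle of height $N+1$. Entire curves give almost as much.

\begin{theorem}\label{transfer}
There is an absolute constant $A$ with the following property. Fix a type, $r\in\{1,2\}$, and numbers $0<\beta_\nu\leq1$ and $\lambda_\nu>0$ for $\nu=1,2$. Let $\mathcal C\subset U$ be a compact set of positive measure such that $Z_F$ has an entire curve for every $F\in\mathcal C$. Then there are $F\in\mathcal C$ and subspaces $B_\nu\subset U$ with
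$$\codim B_\nu\leq A\beta_\nu^{-1}\Delta_r\log\Delta$$
for which the following holds. For every hyperbolic Zariski closed subset $Z'\subset Z_F$, possibly empty, there are a nonconstant map $\varphi\colon C\to Z_F$ with image not contained in $Z'$, and relation bundles $M_\nu$ for $(\varphi,B_\nu)$, such that
\begin{equation}\label{upper}
\sum_{\nu=1}^2\lambda_\nu\big(\hgt M_\nu-N-1-2g\beta_\nu\big)<0.
\end{equation}
\end{theorem}

The proof occupies this section. Here the type is fixed, and $O$ and $o$ refer to a parameter $T\to\infty$.

\subsection{Polynomial discs}\label{s21}
Let $\D_\rho$ be the closed disc of radius $\rho$ about $0$. We use the standard Hermitian metrics, and $\omega$ is the Fubini--Study form in the class of $\O(1)$. A holomorphic map $f$ from a disc to $\G$ has a holomorphic frame $P(z)\colon\C^r\to V$. If $p=\wedge^rP$ is its Pl\"ucker vector, then the characteristic of $f$ is
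$$T(f;z,\rho)=\int_0^\rho\Big(\int_{|\zeta-z|<t}f^*\omega\Big)\frac{dt}{t}=\int_0^{2\pi}\log|p(z+\rho e^{i\theta})|\frac{d\theta}{2\pi}-\log|p(z)|.$$
We write $T(f)=T(f;0,1)$.

\begin{lemma}\label{reference}
There is an absolute constant $\alpha$ with the following property. If $Z_F$ has an entire curve, then for infinitely many $T=2^l$ there is a holomorphic map $f\colon\D_4\to Z_F$ with $T(f)\geq T$, with a frame $P$, and with a holomorphic matrix $Q$, such that
$$QP=\mathrm{Id}_r,\qquad P(0)^*P(0)=\mathrm{Id}_r,\qquad |P|,|Q|\leq e^{\alpha T}.$$
\end{lemma}

\begin{proof}
By \cite{Bro78} there is an entire curve $f$ in $Z_F$ with bounded derivative. The function $h(\rho)=\sup_zT(f;z,\rho)$ tends to infinity and is $O(\rho^2)$. So $h(16\rho)\leq16^3h(\rho)$ for arbitrarily large $\rho$. After an affine change of variable we get $T\leq T(f)<2T$ for a large power $T$ of $2$, and $T(f;z,16)\leq2^{14}T$ for all $z$.

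By the factorization of positive matrix functions on the circle \cite[Chapter 8]{PS86}, $f$ has a holomorphic frame $P$ on $\D_8$ which is orthonormal on the boundary. Then $P$ has operator norm at most $1$. Moreover $-\log|p(z)|$ is the Green potential of $f^*\omega$ in $\D_8$, which is at most $T(f;z,16)$. Hence $|p|$ and all singular values of $P$ are at least $e^{-2^{14}T}$.

The corona theorem, with its polynomial bound \cite{Ros80}, gives holomorphic functions $h_I$ with $\sum h_Ip_I=1$ and with $\log|h_I|$ at most an absolute multiple of $T$. Combining the adjugates of the $r\times r$ submatrices of $P$ with these coefficients gives $Q$. Finally, replace $(P,Q)$ by $(P\gamma,\gamma^{-1}Q)$, where $\gamma=(P(0)^*P(0))^{-1/2}$.
\end{proof}

Let $\alpha'$ be an absolute integer, sufficiently large in terms of $\alpha$. Consider the vector space of triples $w=(F,P,Q)$, where $F\in U$, and $P,Q$ are matrices of the above sizes whose entries are polynomials of degree less than $\alpha'd_cT$. Its dimension is $O(T)$. Let $\cJ$ be the algebraic subset defined by
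\begin{equation}\label{jets}
Q(z)P(z)\equiv\mathrm{Id}_r\pmod{z^{\alpha'T}},\qquad F_j(P(z)s)\equiv0\pmod{z^{\alpha'd_jT}}
\end{equation}
for all $j$ and all $s\in\C^r$. The condition on $F_j$ consists of $\alpha'd_j(d_j+1)^{r-1}T$ equations of degree $d_j+1$. By B\'ezout's inequality, the sum $\deg\cJ$ of the degrees of the irreducible components satisfies
\begin{equation}\label{bezout}
\log\deg\cJ\leq A\,T\Delta_r\log\Delta
\end{equation}
with $A$ absolute. We put $\tau=T^{-1/3}$ and
$$\|w\|^2=\frac1T\Big(|F|^2+|P(0)|^2+e^{-2\alpha T}\int_0^{2\pi}\big(|P|^2+|Q|^2\big)(4e^{i\theta})\frac{d\theta}{2\pi}\Big),$$
$$\psi(w)=\int_0^{2\pi}\log|p(e^{i\theta})|\frac{d\theta}{2\pi}.$$
The first expression is a Hermitian norm, and $\psi$ is plurisubharmonic.

If $\|w\|\leq2$ and $T$ is large, then $|F|,|P(0)|\leq2\sqrt T$, and $|P|,|Q|\leq e^{(\alpha+1)T}$ on $\D_3$. If also $w\in\cJ$, then the Schwarz lemma gives $QP=\mathrm{Id}_r+o(1)$ on $\D_2$. So $|P(z)s|\geq e^{-(\alpha+2)T}|s|$ there, and $P$ defines a map $f_w\colon\D_2\to\G$. At such points $\psi$ is smooth, $|\psi|=O(T)$, and
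\begin{equation}\label{char}
T(f_w)\geq\psi(w)-O(\log T).
\end{equation}
A tangent vector $(G,\dot P,\dot Q)$ defines a section $\xi$ of $f_w^*T_\G$. The Levi form of $\psi$ on this vector is a fixed positive multiple of the mean of $|\xi|^2$ over the unit circle.

\begin{lemma}\label{select}
For infinitely many $T$ there is a point $w=(F,P,Q)\in\cJ$ with $\|w\|\leq2$, $F\in\mathcal C$ and $\psi(w)\geq T-2$, which has the following property. For $\nu=1,2$ there are a subspace $B_\nu\subset U$ of codimension at most $A\beta_\nu^{-1}\Delta_r\log\Delta$, and a linear map $G\mapsto(G,\dot P_G,\dot Q_G)$ from $B_\nu$ to the Zariski tangent space of $\cJ$ at $w$, such that
$$\|(G,\dot P_G,\dot Q_G)\|+\|\xi_G\|_{L^2(\partial\D_1)}\leq e^{\beta_\nu T+o(T)}|G|.$$
\end{lemma}

\begin{proof}
Let $\mathcal C_T$ be the compact set of $F\in\mathcal C$ over which $\cJ$ has a point with $\|w\|\leq\tau$ and $\psi(w)\geq T-1$. For large $T$, the Taylor polynomials of the matrices in Lemma \ref{reference} give such a point. So each $F\in\mathcal C$ lies in infinitely many $\mathcal C_{2^l}$. By the Borel--Cantelli lemma, $\mathcal C_{2^l}$ has measure at least $l^{-2}$ for infinitely many $l$. We use only these values of $T=2^l$.

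The components of $\cJ$ which do not dominate $U$ project to a null set, and there are $O(T)$ possible dimensions. Hence there is a union $\cJ'$ of dominating components, all of one dimension $m$, which contains such points over a compact set $\mathcal C'\subset\mathcal C$ of measure at least $e^{-o(T)}$.

We give $\cJ'\cap\{\|w\|<2\}$ the K\"ahler metric with potential $u=\|w\|^2+T^{-2}\psi$. It dominates the Euclidean metric. Let $\Omega=\cJ'\cap\{\|w\|<1+\tau\}$. To bound the volume of $\Omega$, put
$$v=(1+\tau)\|w\|^2-\tau(1+\tau)^2-\tau^2.$$
The difference $v-\|w\|^2$ is at most $-\tau^2$ for $\|w\|\leq1+\tau$, and at least $\tau^2$ for $\|w\|\geq1+2\tau$. On the other hand $T^{-2}|\psi|=o(\tau^2)$. So a regularized maximum of $u$ and $v$ is a plurisubharmonic function which equals $u$ on $\Omega$ and equals $v$ for $\|w\|\geq1+2\tau$. By Stokes' theorem it has the same Monge--Amp\`ere mass as $v$ on $\cJ'\cap\{\|w\|<1+3\tau\}$. With $b_m=\pi^m/m!$, the bound of volume by degree gives
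\begin{equation}\label{volume}
\mathrm{vol}_u(\Omega)\leq(1+\tau)^m(1+3\tau)^{2m}b_m\deg\cJ\leq e^{o(T)}b_m\deg\cJ.
\end{equation}

Give $U$ the norm $T^{-1/2}|F|$, and let $k=\dim U$. At a regular point of $\Omega$, let $\sigma_1,\ldots,\sigma_k\leq1$ be the singular values of the differential of the projection to $U$, for the metric defined by $u$. The function $\chi=\max\{\psi-T+2,0\}$ is plurisubharmonic, and it is $O(T)$ on $\Omega$. For almost every $F\in\mathcal C'$, the fibre of $\cJ'$ has pure dimension $m-k$, and it contains a point with $\|w\|\leq\tau$ and $\chi\geq1$. Apply the submean inequality on analytic sets \cite[Chapter III, \S\S5--6]{Dem12} in the unit ball about this point. It shows that the integral of $\chi$ over the fibre of $\Omega$ is at least $b_{m-k}$. The coarea formula now gives
$$\int_{\Omega\cap\{F\in\mathcal C'\}}\chi\,\prod_i\sigma_i^2\ d\mathrm{vol}_u\geq e^{-o(T)}b_{m-k}.$$

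We have $b_{m-k}\geq\pi^{-k}b_m$. So by \eqref{volume} there is a regular point of $\Omega$ over $\mathcal C'$ at which $\chi>0$ and $\prod\sigma_i^2\geq e^{-o(T)}/\deg\cJ$. By \eqref{bezout}, at most $A\beta_\nu^{-1}\Delta_r\log\Delta$ of the $\sigma_i$ are smaller than $e^{-\beta_\nu T}$. Let $B_\nu$ be the span of the other singular directions in $U$, and take the lifts of least norm. The metric defined by $u$ controls both norms in the statement, up to a power of $T$.
\end{proof}

Fix $w$ as in Lemma \ref{select}, and put $f=f_w$. For $z\in\D_2$ consider
$$\mathcal A_\nu(z)\colon B_\nu\oplus\gl\to T_{\G,f(z)},\qquad(G,a)\mapsto\xi_G(z)-a|_{f(z)},$$
where $a|_\Lambda\in\mathrm{Hom}(\Lambda,V/\Lambda)$ is induced by $a$. Because of the summand $\gl$, this map is onto, and its $g$ singular values are bounded below by a positive constant. Its kernel $M_\nu(z)$ defines a holomorphic map to a Grassmannian. The Pl\"ucker coordinates of that map are the components of $\wedge^g\mathcal A_\nu$, which are sections of $f^*\O(N+1)$. Jensen's formula, the concavity of the logarithm and \eqref{char} give
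\begin{equation}\label{jensen}
\begin{split}
T(M_\nu)&=(N+1)T(f)+\int_0^{2\pi}\log|\wedge^g\mathcal A_\nu(e^{i\theta})|\frac{d\theta}{2\pi}-\log|\wedge^g\mathcal A_\nu(0)|\\
&\leq\big(N+1+g\beta_\nu+o(1)\big)T(f).
\end{split}
\end{equation}

We claim that, uniformly for $z\in\D_1$ and for unit vectors $(G,a)\in M_\nu(z)$,
\begin{equation}\label{approx}
F|_{f(z)}=o(1),\qquad (G+a\cdot F)|_{f(z)}=o(1).
\end{equation}
Indeed, $aP=\dot P_G+P\gamma$ at $z$ for some $r\times r$ matrix $\gamma$, and so
$$(G_j+a\cdot F_j)(Ps)=\big[G_j(Ps)+(dF_j)_{Ps}(\dot P_Gs)\big]+(dF_j)_{Ps}(P\gamma s).$$
The last term is the derivative of the form $s\mapsto F_j(Ps)$ in the direction $\gamma s$. By \eqref{jets} and its linearization, this form and the bracket vanish to order $\alpha'd_jT$ at $z=0$. So their size on $\D_1$ is at most $3^{-\alpha'd_jT}$ times their size on $\D_3$. The latter size, the norm of $\gamma$, and the ratio $|s|^{d_j}/|Ps|^{d_j}$ are all at most $e^{\alpha''d_jT}$ for large $T$, where $\alpha''$ depends only on $\alpha$. This proves \eqref{approx}, by the choice of $\alpha'$.

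\subsection{Passing to the limit}\label{s22}
The currents below have bidimension $(1,1)$. By the Skoda--El Mir theorem, the restriction of a closed positive current to a closed algebraic subset, or to its complement, is again closed \cite[Chapter III, \S2]{Dem12}. The next lemma is close to \cite[Section 4]{GHX26a}.

\begin{lemma}\label{curve}
Let $\cZ'\subset\cZ$ be closed algebraic subsets of a projective manifold, and let $\Theta$ be a real divisor class. Suppose that a closed positive current $\T$ is supported on $\cZ$, has no mass on $\cZ'$, and satisfies $\Theta\cdot\T<0$. Then $\Theta$ has negative degree on some irreducible curve in $\cZ$ which is not contained in $\cZ'$.
\end{lemma}

\begin{proof}
Let $\cY\subset\cZ$ be a minimal closed algebraic set which supports a current with these properties, and call that current $\T$. By minimality, the part of $\T$ on any proper closed algebraic subset of $\cY$ has nonnegative $\Theta$-degree, so it can be removed. In particular $\cY$ is irreducible, and it is not contained in $\cZ'$.

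Suppose that the conclusion fails. Then $\Theta$ is nonnegative on all covering families of curves on $\cY$. By \cite{BDPP13}, it is pseudoeffective on a resolution of $\cY$. Adding a small ample class, we get a rational class $\Theta'$ which is big on $\cY$ and satisfies $\Theta'\cdot\T<0$. Let $s$ be a nonzero section on $\cY$ of a multiple of $\Theta'$, and let $\theta$ be the curvature of a smooth metric on this multiple. Remove the part of $\T$ on $\{s=0\}\cup\mathrm{Sing}\,\cY$. We still have $\Theta'\cdot\T<0$.

Extend $|s|^2$ to a smooth nonnegative function on the ambient manifold. On $\cY_{\mathrm{reg}}$, and for $t>0$,
$$dd^c\log(|s|^2+t)\geq-\frac{|s|^2}{|s|^2+t}\,\theta.$$
A closed positive current supported on a submanifold is a current on that submanifold. So we may integrate this inequality against $\T$. The left side gives zero. Letting $t\to0$, we get $\Theta'\cdot\T\geq0$, a contradiction.
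\end{proof}

We also use the following theorem of Duval \cite{Du08}. Consider holomorphic discs in a compact Hermitian manifold, for which the ratio of boundary length to area tends to zero. Suppose that their normalized currents of integration converge to a current with positive mass on a compact set. Then some entire curve meets that set in positive area. If the set is analytic, the curve is therefore contained in it.

\begin{proof}[Proof of Theorem \ref{transfer}]
Pass to a subsequence along which $F$ converges in $\mathcal C$, and each $B_\nu$ has constant dimension and converges. We keep the names $F$ and $B_\nu$ for the limits. Identify the varying subspaces with their limits by unitary maps tending to the identity. Then the maps $\Phi=(f,M_1,M_2)$ take values in a fixed product of three Grassmannians. Let $H_0,H_1,H_2$ be the three Pl\"ucker classes, and put
$$\T_T=\frac1{T(f)}\int_0^1\Phi_*[\D_\rho]\,\frac{d\rho}\rho.$$
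By \eqref{jensen} these positive currents have bounded mass. Let $\T$ be a limit of a subsequence. Then $H_0\cdot\T=1$ and $H_\nu\cdot\T\leq N+1+g\beta_\nu$.

We check that $\T$ is closed. The map $\Phi$ is rational of degree $O(T)$, and so it has area $O(T)$. On $\D_1$ its derivative is at most $e^{O(T)}$, and its characteristic is $O(T)$. Let $\mathrm{ar}(s)$ and $\mathrm{len}(s)$ be the area and the boundary length of $\Phi$ on the disc of radius $e^{-s}$. By the Cauchy--Schwarz inequality,
$$\int_{s}^{2s}\mathrm{len}=O\big(\sqrt{s\cdot\mathrm{ar}(s)}\big)=O(\sqrt T),\qquad\int_0^1\mathrm{len}=O(\sqrt T).$$
The derivative bound takes care of all $s$ beyond a fixed multiple of $T$. Hence $\int_0^\infty\mathrm{len}=O(\sqrt T\log T)=o(T(f))$, and Stokes' theorem shows that $\T$ is closed.

Let $\cZ$ be the closed algebraic set of triples $(\Lambda,M_1,M_2)$ such that $\Lambda\in Z_F$ and both $M_\nu$ satisfy \eqref{rel}. By \eqref{approx}, $\T$ is supported on $\cZ$. Let $\cZ'\subset\cZ$ be the preimage of $Z'$. We claim that the part of $\T$ on $\cZ'$ has $H_0$-degree zero.

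Suppose that this degree is $m_0>0$. Fix a neighbourhood $\mathcal V$ of $Z'$ in $\G$ and an integer $k$. For large $T$, the quantity
$$\int_{\D_\rho\cap f^{-1}\mathcal V}f^*\omega-\frac{m_0}2\int_{\D_\rho}f^*\omega-k\cdot\mathrm{length}\,f(\partial\D_\rho)$$
has positive integral against $d\rho/\rho$ on $(0,1)$. So it is positive for some $\rho$. Shrinking $\mathcal V$ and letting $k\to\infty$, we obtain discs to which Duval's theorem applies. It gives an entire curve in $Z'$, which is a contradiction.

Let $\Theta=\sum_\nu\lambda_\nu(H_\nu-(N+1+2g\beta_\nu)H_0)$. Then $\Theta\cdot\T<0$. By the claim, this remains true after removing the part of $\T$ on $\cZ'$. Lemma \ref{curve} gives a curve in $\cZ$, not contained in $\cZ'$, on which $\Theta$ is negative. Its $H_0$-degree must be positive, and its normalization is the required curve $C$.
\end{proof}

\section{Heights of relation bundles}\label{s3}

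In this section $F$ is good, $\varphi\colon C\to Z_F$ is nonconstant, and $M$ is a relation bundle for $(\varphi,B)$. If $r=1$, we assume that $\varphi(C)$ is not a line. We write $q=\dim Z_F$, and we use the same letter for a vector space and the corresponding trivial bundle on $C$.

For a bundle $\mathcal E$ on $C$, let $\mathcal E^{\geq s}$ be the step of the Harder--Narasimhan filtration formed by the slopes at least $s$. Morphisms preserve these steps. We also use that a subsheaf of a trivial bundle has degree at most zero, and that symmetric powers of semistable bundles are semistable \cite[Section 6.4]{Laz04}.

Let $\mu=\mu_{\max}(V/\Lambda)$. Since $V/\Lambda$ is globally generated of degree $1$, we have $0<\mu\leq1$. For any subbundle $\Lambda'\subset V$, contraction gives an injection
\begin{equation}\label{inject}
\Sym^dV/\Sym^d\Lambda'\hookrightarrow\Sym^{d-1}V\otimes V/\Lambda'.
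\end{equation}
In particular, all slopes of $\Sym^dV/\Sym^d\Lambda$ are at most $\mu$. The subbundle $R=\bigoplus_j\Sym^{d_j}\Lambda$ of $U^*$ has degree $-\Delta_r$ and rank $g-q$.

\begin{lemma}\label{W}
Let $W^\circ=(B+J_F)^\perp\subset U^*$. There is a subbundle $W\subset U^*$ which contains $W^\circ\oplus R$, annihilates $\gl_\Lambda\cdot F$, and satisfies
$$\rk(W/R)\leq\dim W^\circ+q,\qquad \hgt M\geq\Delta_r-\deg(W/R).$$
\end{lemma}

\begin{proof}
Let $\rho(G,a)=G+a\cdot F$, and let $W$ be the annihilator of the subsheaf $\rho(M)+I_F$ of $U$. It contains $W^\circ$ and $R$, and their sum is direct by \eqref{transv}. The transpose of $\rho$ identifies $W/W^\circ$ with the intersection of $M^\perp$ and the constant subspace $\rho^*(I_F^\perp)$. So $W/W^\circ$ has rank at most $g$, and the quotient of $M^\perp$ by it embeds in a trivial bundle. Hence $\deg W\geq\deg M^\perp=-\hgt M$.
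\end{proof}

If $B=U$, then $W^\circ=0$, and we get $\hgt M\geq\Delta_r-\mu q$ at once. This is the classical estimate. We show that it survives for a much smaller $B$.

\begin{theorem}\label{lower}
If $\codim B\leq\Delta_rL^4$, then $\hgt M\geq\Delta_r-\mu q-O(\Delta_rL^{-3})$.
\end{theorem}

Let $E_t\subset\Sym^tV$ be the preimage of $(\Sym^tV/\Sym^t\Lambda)^{\geq\varepsilon}$. Contraction by constant forms preserves $\bigoplus_tE_t$. The quotient $\Sym^tV/\Sym^t\Lambda$ is globally generated of degree $\delta_r(t)$, so its subbundles have degree at most $\delta_r(t)$. Therefore
\begin{equation}\label{rankE}
\rk E_t\leq(t+1)^{r-1}+\delta_r(t)/\varepsilon.
\end{equation}
This bound does not depend on $N$. We call an index $j$ \emph{low} if $d_j\leq D$, and \emph{high} otherwise.

\subsection{Equations of low degree}
Let $W_0$, $W_0^\circ$ and $R_0$ be the intersections of $W$, $W^\circ$ and $R$ with $\bigoplus_{j\text{ low}}\Sym^{d_j}V$. Put $b_0=\dim W_0^\circ$ and $w_0=\rk(W_0/R_0)-b_0\geq0$.

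\begin{lemma}\label{low}
We have $\deg(W_0/R_0)\leq(\mu+\varepsilon)w_0+\varepsilon b_0+O(L^{174})$.
\end{lemma}

\begin{proof}
Let $W^+\subset W_0$ be the preimage of $(W_0/R_0)^{\geq\varepsilon}$. Then $W^+\subset\bigoplus_{j\text{ low}}E_{d_j}$. By \eqref{rankE}, the bundle $\bigoplus_{t\leq\min\{D,d_c\}}E_t$ has rank $O(D^3/\varepsilon)=O(L^{58})$. Apply Lemma \ref{sard} to its fibre at a general point. Since $W_0^\circ\perp J_F$, the intersection $W^+\cap W_0^\circ$ has rank $O(L^{174})$. Thus $W^+/R_0$ has rank at most $w_0+O(L^{174})$, and its slopes are at most $\mu$. The quotient $W_0/W^+$ has rank at most $w_0+b_0$, and its slopes are less than $\varepsilon$.
\end{proof}

\subsection{Equations of high degree}

\begin{lemma}\label{high}
Let $d>D$. Let $\mathcal W\subset\Sym^dV$ be a subbundle of rank $b+w$ which contains $\Sym^d\Lambda$ and a constant subspace $\mathcal W^\circ$ of dimension $b$. Then
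$$\deg(\mathcal W/\Sym^d\Lambda)\leq(\mu+\varepsilon)w+2\varepsilon b+O(\delta_r(d)L^{-3}).$$
\end{lemma}

\begin{proof}
Let $\Sigma\subset X_F$ be the irreducible variety of dimension $r$ swept out by the spaces $\P(\Lambda_z)$ for $z\in C$. If $r=1$, then $\deg\Sigma>t_0$ by Lemma \ref{lowcurves}. If $r=2$, then $\Sigma$ is not a plane, because the lines in $X_F$ are disjoint. Applying the same lemma to a general hyperplane section, we again get $\deg\Sigma>t_0$.

Any $t+1$ distinct points impose independent conditions on forms of degree $t$. Cutting $\Sigma$ by $r$ general hyperplanes, we find that it imposes at least $\binom{t_0+r+1}{r+1}$ conditions on $S_{t_0}$. As $1/\varepsilon\leq t_0/3$, this number is larger than the bound \eqref{rankE} for $\rk E_{t_0}$. So for each $z\in C$ there is a form $G_z\in S_{t_0}$ which annihilates the fibre $E_{t_0}(z)$ and does not vanish on $\Sigma$. Since $S_{d-t_0}\ip E_d\subset E_{t_0}$, we have $G_z\ip E_d(z)=0$.

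Let $\mathcal W^+\subset E_d$ be the preimage of $(\mathcal W/\Sym^d\Lambda)^{\geq\varepsilon}$, and let $\mathcal N=\mathcal W^+\cap\mathcal W^\circ$. Put $s=\lceil1/\varepsilon\rceil$. Choose general points $z_1,\ldots,z_s$ of $C$ one after another. Let $\rho_i$ be the generic rank of the image of $\mathcal N$ in $\mathcal W^\circ/(\mathcal N(z_1)+\cdots+\mathcal N(z_i))$. The $\rho_i$ do not increase, and $\rho_0+\cdots+\rho_{s-1}\leq b$. Hence $\rho_s\leq\varepsilon b$.

Let $G=G_{z_1}\cdots G_{z_s}$. It has degree $u=st_0=O(L^{14})$, so $u<d$. Contraction by $G$ kills every $\mathcal N(z_i)$. Therefore $G\ip\mathcal W^+$ has rank at most $w+\varepsilon b$. Its saturation $\mathcal W'\subset\Sym^{d-u}V$ contains $\Sym^{d-u}\Lambda$, because $G$ does not vanish on $\Sigma$. The kernel of $\mathcal W^+\to\mathcal W'$ lies in a trivial bundle, and so
$$\deg\mathcal W^+\leq\deg\mathcal W'\leq-\delta_r(d-u)+\mu(w+\varepsilon b).$$
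Finally, $\deg(\mathcal W/\mathcal W^+)\leq\varepsilon(b+w)$, and $\delta_r(d)-\delta_r(d-u)\leq2u\,\delta_r(d)/d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
For each high $j$, intersect $W$ with $\bigoplus_{i\leq j}\Sym^{d_i}V$ and project to the last summand. Let $W_j$ be the saturation of the image. The same construction applied to $W^\circ$ gives a constant subspace of $W_j$, say of dimension $b_j$. Also $W_j\supset\Sym^{d_j}\Lambda$. Put $w_j=\rk W_j-b_j$. With all sums taken over the high indices, we have
$$\deg(W/R)\leq\deg(W_0/R_0)+\sum\deg(W_j/\Sym^{d_j}\Lambda),$$
$$b_0+\sum b_j=\dim W^\circ\leq\Delta_rL^4,$$
and, by Lemma \ref{W},
$$w_0+\sum w_j\leq q+\sum\rk\Sym^{d_j}\Lambda\leq q+2\Delta_r/D.$$
Since $q\leq2\Delta$, Lemmas \ref{low} and \ref{high} give $\deg(W/R)\leq\mu q+O(\Delta_rL^{-3})$. Now apply Lemma \ref{W}.
\end{proof}

\subsection{Curves on a slowly moving line}
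Here $r=1$. At the threshold of Theorem \ref{main}, Theorem \ref{lower} is not enough when $\mu$ is close to $1$. Put
$$\eta=1-\mu,\qquad\kappa=\Delta-N-1,$$
and assume that $\eta<1/2$. A subbundle of $V/\Lambda$ of slope $\mu$ has degree at most $1$, so it has rank one. Write it as $\ell/\Lambda$. Then $\ell\subset V$ has rank two and degree $-\eta$. It defines a moving line through the point $\varphi(z)$. Both $\ell^*$ and $V/\ell$ are globally generated of degree $\eta$, so their slopes are at most $\eta$.

\begin{lemma}\label{nearline}
Suppose that $F_i|_\ell$ is not identically zero, and let $\Delta'=\sum_{j\geq i}d_j$. Then
$$\hgt M\geq N+1+\tfrac18\min\{\kappa,\Delta'/2\}-\eta(n+\codim B)-O(\sqrt N).$$
\end{lemma}

\begin{proof}
As $F_i$ vanishes on $\Lambda$, it gives a nonzero section of $\Sym^{d_i-1}\ell^*\otimes(\ell/\Lambda)^*$. The slopes of this bundle are at most $d_i\eta-1$. Hence $d_j\eta\geq1$ for all $j\geq i$.

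Let $\mathcal K$ be the intersection of $W/R$ with $\bigoplus_j\Sym^{d_j}\ell/\Sym^{d_j}\Lambda$. By \eqref{inject} and Lemma \ref{W},
\begin{equation}\label{split}
\deg(W/R)\leq\deg\mathcal K+\eta(n+\codim B).
\end{equation}
Contraction identifies $\Sym^d\ell/\Sym^d\Lambda$ with $\Sym^{d-1}\ell\otimes\ell/\Lambda$. So $\mathcal K=\Psi\otimes\ell/\Lambda$ for a subbundle $\Psi\subset\bigoplus_j\Sym^{d_j-1}\ell$. If a linear form $h$ vanishes on $\Lambda$ and $v\in V$, then $h\,\partial_vF\in\gl_\Lambda\cdot F$. It follows that every $\psi\in\Psi$ satisfies $\sum_j\langle\psi_j,\partial_vF_j\rangle=0$ for all $v$. Lemma \ref{matrix} with $k_j=d_j$ gives
$$\rk\Psi\leq\kappa+O(\sqrt N).$$

Let $\Psi'$ and $\Gamma_j$ be the steps of the Harder--Narasimhan filtrations of $\Psi$ and $\Sym^{d_j-1}\ell$ formed by the slopes greater than $-1/8$. Then $\Psi'\subset\bigoplus_j\Gamma_j$. We claim that each $\Gamma_j$ has the form in Lemma \ref{matrix}, with $k_j\leq d_j/2$ for $j\geq i$.

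If $\ell$ is semistable, then $\Sym^{d_j-1}\ell$ is semistable of slope $-(d_j-1)\eta/2$. So $\Gamma_j$ is zero or everything, and it is zero for $j\geq i$. Otherwise, let $y\subset\ell$ be the destabilizing line bundle. The Harder--Narasimhan filtration of $\Sym^{d_j-1}\ell$ is then the filtration by powers of $y$. Its quotients $y^{d_j-1-k}\otimes(\ell/y)^k$ have degree at most $-k\eta/2$. For $j\geq i$ only the values $k<d_j/4$ can contribute, and $\lceil d_j/4\rceil\leq d_j/2$. This proves the claim.

Lemma \ref{matrix} now gives $\rk\Psi'\leq\max\{\kappa-\Delta'/2,0\}+O(\sqrt N)$. Since $\deg\Psi'\leq0$ and $\deg\ell/\Lambda\leq1$, we get
$$\deg\mathcal K\leq\tfrac78\rk\Psi+\tfrac18\rk\Psi'\leq\kappa-\tfrac18\min\{\kappa,\Delta'/2\}+O(\sqrt N).$$
The result follows from \eqref{split} and Lemma \ref{W}.
\end{proof}

\section{Hyperbolicity}\label{s4}

We now compare the two bounds for the height. The set of $F$ for which $Z_F$ has an entire curve is closed. If it is not null, then its intersection with any set of full measure contains a compact set of positive measure.

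\begin{proof}[Proof of Theorem \ref{fano}]
Take $r=2$, and suppose that the theorem fails. Choose a compact set $\mathcal C$ of positive measure, consisting of good $F$ for which $Z_F$ has an entire curve. Apply Theorem \ref{transfer} with $\beta_\nu=1/100$, $\lambda_\nu=1$ and $Z'=\emptyset$. One of the two relation bundles has height less than $1.04N+1$, and its subspace $B$ has codimension $O(\Delta_2L)$.

Here $q=2N-2-\sum(d_j+1)\leq0.1N$ and $\Delta_2\geq\sum(d_j+1)\geq1.9N$. Theorem \ref{lower} gives
$$(1-o(1))\Delta_2\leq1.14N+1\leq0.6\Delta_2+1,$$
which is false for large $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence of (a) and (b), and the implication from (c) to (a), follow from the facts on lines recalled in Section \ref{s0}. Clearly (d) implies (c). Assume (a). Then $2N-1\leq3\Delta/2$, so only finitely many types have $\Delta$ below a given bound. We may therefore assume that $\Delta$ is large. Then \eqref{standing} holds, and
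\begin{equation}\label{kappa}
\kappa\geq n-2,\qquad\kappa\geq\Delta/5.
\end{equation}
The set in (d) is open, so we only have to show that it has full measure.

Let $c'$ be the least index such that $\sum_{j\leq c'}(d_j+1)\geq0.96\sum_j(d_j+1)$, and let $Y_F$ be the zero locus of $F_1,\ldots,F_{c'}$. By the minimality of $c'$,
\begin{equation}\label{top}
\sum_{j\geq c'}d_j\geq\tfrac23\cdot0.04\,\Delta\geq\Delta/40.
\end{equation}
The type of $Y_F$ satisfies \eqref{standing}, and its total degree is at least $\Delta/2$. Apply Theorem \ref{fano} and Lemma \ref{lowcurves} to it, and use Fubini's theorem. We find that almost every $F$ has the following properties: $F$ is good, $X_F$ contains no line, the lines of $Y_F$ are pairwise disjoint, and the variety of lines of $Y_F$ is hyperbolic.

For such an $F$, let $Z'$ be the intersection of $X_F$ with the union of the lines of $Y_F$. Then $Z'$ is hyperbolic. Indeed, the universal line maps homeomorphically onto this union. So an entire curve in $Z'$ has a continuous lift with analytic graph, and this lift is holomorphic. Its projection to the variety of lines is constant. Hence the curve lies in one line, and this line is then contained in $X_F$, which is impossible.

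Suppose that (d) fails. Choose a compact set $\mathcal C$ of positive measure, consisting of $F$ as above for which $X_F$ has an entire curve. Apply Theorem \ref{transfer} with $r=1$, with the set $Z'$ just defined, and with
$$\beta_1=L^{-2},\qquad\lambda_1=L^{3/2},\qquad\beta_2=10^{-4},\qquad\lambda_2=1.$$
We obtain $F\in\mathcal C$, a map $\varphi\colon C\to X_F$ with image not contained in $Z'$, and relation bundles $M_1,M_2$. We have $\codim B_1=O(\Delta L^3)$ and $\codim B_2=O(\Delta L)$. Put $e_\nu=\hgt M_\nu-N-1$. Since $g=N\leq\Delta$, inequality \eqref{upper} gives
\begin{equation}\label{final}
L^{3/2}e_1+e_2\leq2\cdot10^{-4}\Delta+o(\Delta).
\end{equation}
With $\eta=1-\mu$, Theorem \ref{lower} and \eqref{kappa} give
\begin{equation}\label{e1}
e_1\geq\kappa-\mu n-O(\Delta L^{-3})\geq\eta\Delta/5-O(\Delta L^{-3}).
\end{equation}

Suppose first that $\eta\geq L^{-5/4}$. Then $L^{3/2}e_1\geq L^{1/4}\Delta/5-o(\Delta)$, while $e_2\geq-\Delta-1$. This contradicts \eqref{final}.

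Suppose now that $\eta<L^{-5/4}$. Then the moving line $\ell$ is defined. As $\varphi(C)\not\subset Z'$, there is an index $i\leq c'$ such that $F_i|_\ell$ is not identically zero. We have $\eta(n+\codim B_2)=o(\Delta)$. So Lemma \ref{nearline}, together with \eqref{kappa} and \eqref{top}, gives $e_2\geq\Delta/640-o(\Delta)$. By \eqref{e1} we have $L^{3/2}e_1\geq-o(\Delta)$. Since $1/640>2\cdot10^{-4}$, this again contradicts \eqref{final}.
\end{proof}

\begin{corollary}
There is $n_0$ such that, for all $n\geq n_0$, $d\geq2$ and $c\geq1$, almost every intersection of $c$ hypersurfaces of degree $d$ in $\P^{n+c}$ is hyperbolic if $c(d-1)\geq2n-1$, and none is hyperbolic otherwise.
\end{corollary}

\begin{proof}
The finitely many excluded types have bounded dimension.
\end{proof}

\begin{corollary}
For all but finitely many types with $\Delta\geq2n+c-1$, the following holds. Among the $F$ whose coefficients are Gaussian integers of absolute value at most $H$, the proportion for which $X_F$ is smooth and hyperbolic tends to $1$ as $H\to\infty$.
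\end{corollary}

\begin{proof}
The other $F$ lie in a closed cone of measure zero. Its intersection with the unit polydisc is compact and null, so it has Jordan content zero.
\end{proof}

Some exceptions in Theorem \ref{main} are necessary. Plane cubics and quartic surfaces satisfy (a), and they are not hyperbolic. In view of \cite{Seo26}, we expect that there are no exceptions of dimension at least $3$.

\begin{thebibliography}{GHX26b}

\bibitem[BP26]{BP26} F. Bastianelli and G. Pacienza, \emph{Subvarieties of complete intersections of large degree}, arXiv:2602.13083.

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem[Bro78]{Bro78} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978), 213--219.

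\bibitem[Br14]{Br14} D. Brotbek, \emph{Hyperbolicity related problems for complete intersection varieties}, Compos. Math. 150 (2014), 369--395.

\bibitem[Br17]{Br17} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES 126 (2017), 1--34.

\bibitem[Cl86]{Cl86} H. Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 629--636.

\bibitem[CR19]{CR19} I. Coskun and E. Riedl, \emph{Algebraic hyperbolicity of the very general quintic surface in $\P^3$}, Adv. Math. 350 (2019), 1314--1323.

\bibitem[DM98]{DM98} O. Debarre and L. Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. 312 (1998), 549--574.

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Dem18]{Dem18} J.-P. Demailly, \emph{Recent results on the Kobayashi and Green--Griffiths--Lang conjectures}, arXiv:1801.04765 (numbering as cited in \cite{GFU20}).

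\bibitem[Du08]{Du08} J. Duval, \emph{Sur le lemme de Brody}, Invent. Math. 173 (2008), 305--314.

\bibitem[Ein88]{Ein88} L. Ein, \emph{Subvarieties of generic complete intersections}, Invent. Math. 94 (1988), 163--169.

\bibitem[GFU20]{GFU20} N. Garcia-Fritz and G. Urz\'ua, \emph{Families of explicit quasi-hyperbolic and hyperbolic surfaces}, Math. Z. 296 (2020); arXiv:1804.07671.

\bibitem[GHX26a]{GHX26a} B. Guo, L. Hou and S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.

\bibitem[GHX26b]{GHX26b} B. Guo, L. Hou and S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[PS86]{PS86} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem[Ros80]{Ros80} M. Rosenblum, \emph{A corona theorem for countably many functions}, Integral Equations Operator Theory 3 (1980), 125--137.

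\bibitem[Seo26]{Seo26} H. Seo, \emph{Genus bounds for curves in complete intersections}, arXiv:2612.33217.

\bibitem[Vo96]{Vo96} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213.

\end{thebibliography}
\end{document}
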